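\documentclass[leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\allowdisplaybreaks

\title[Limiting absorption at the critical rate]{Limiting absorption principle on manifolds having ends whose mean curvatures converge at the critical rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Laplace--Beltrami operator on a complete manifold with finitely many expanding ends, on each of which the mean curvature has its own limit. If the mean curvatures converge at the rate $o(1/r)$, we prove a limiting absorption principle in the mean and the absolute continuity of the operator. On a given energy interval, the rate $\kappa/r$ with small $\kappa$ suffices. Smallness cannot be dropped: we construct a Hadamard surface of curvature $-1+O(1/r)$ with singular continuous spectrum. This disproves a conjecture of Jitomirskaya and Liu.
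\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a connected complete noncompact Riemannian manifold of dimension $n\ge2$. Kumura \cite{K13} proved the limiting absorption principle and the absolute continuity of the Laplacian $\Delta$ when the ends of $M$ expand and their mean curvatures have prescribed asymptotics with error $O(r^{-1-\delta})$. An error $O(r^{-1})$ can produce an embedded eigenvalue \cite{K10}. In this paper we treat all rates between these two, and we show that singular continuous spectrum can occur at the rate $O(r^{-1})$.

We begin with the terminology. Assume that the complement of a relatively compact open set $U$ is a disjoint union of \emph{ends with radial coordinates} $E_1,\dots,E_m$. This means that $\partial E_j$ is compact, connected and smooth, and that the normal exponential map identifies $[0,\infty)\times\partial E_j$ with $E_j$. Let $r\ge1$ be a smooth function equal to $\operatorname{dist}(U,\cdot)$ outside a compact set. We consider
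\[
H=-\Delta+V,\qquad R(z)=(H-z)^{-1},
\]
where $V$ is real, bounded and measurable. The main case is $V=0$.

We assume that there are a constant $a>0$, a continuous function $\varrho(r)>0$, and $C^1$ functions $h_j(r)$ with finite limits $\beta_j$ at infinity, such that on $E_j$, for large $r$,
\begin{equation}\label{MC}
\nabla dr\ge\frac ar\,(g-dr\otimes dr),\qquad
|\Delta r-h_j(r)|+|h_j'(r)|+|V|\le\varrho(r).
\end{equation}
We order the ends so that $\beta_1\le\dots\le\beta_m$, and put
\[
\kappa:=\limsup_{r\to\infty}r\varrho(r).
\]
A compact interval in $(\beta_1^2/4,\infty)$ which contains no $\beta_j^2/4$ is called \emph{admissible}. Let $L^2_s$ be the space with norm $\|f\|_s=\|r^sf\|_{L^2(M)}$.

\begin{thm}[\bf Principle of limiting absorption]\label{T1}
Assume \eqref{MC}. Let $I$ be admissible and $s>1/2$.

{\rm(i)} Let $2\le p<\infty$. There is $\kappa_0>0$, depending only on $I,a,\beta_1,\dots,\beta_m,s,p$, such that the following holds if $\kappa<\kappa_0$. For every $f\in L^2_s$, the limits $R(\lambda\pm i0)f$ exist in $L^2_{-s}$ for almost every $\lambda\in I$. Moreover, there are $c,C>0$ such that, for small $\e>0$,
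\[
\Big(\int_I\|R(\lambda\pm i\e)f-R(\lambda\pm i0)f\|_{-s}^p\,d\lambda\Big)^{1/p}\le C\e^c\|f\|_s .
\]

{\rm(ii)} If $\varrho$ is nonincreasing and integrable, then $R(\lambda\pm i\e)$ converges as $\e\downarrow0$ in the operator norm from $L^2_s$ to $L^2_{-s}$, uniformly for $\lambda\in I$.
\end{thm}

\begin{thm}\label{T2}
Assume \eqref{MC}. If $I$ is admissible and $\kappa<\kappa_0(I,a,\beta_1,\dots,\beta_m)$, then $H$ is purely absolutely continuous in the interior of $I$. If $\kappa=0$, then $H$ is purely absolutely continuous on $(\beta_1^2/4,\infty)$.
\end{thm}

\begin{cor}\label{C1}
{\rm(i)} Suppose that on each $E_j$ we have $\nabla dr\ge0$ for large $r$, and that the radial curvatures are $-c_j^2+o(1/r)$ with $c_j>0$. Then $-\Delta$ is purely absolutely continuous above $(n-1)^2\min_jc_j^2/4$.

{\rm(ii)} There is $C>0$ such that, if $V$ is real and bounded on $\mathbb R^n$ and $\limsup|x||V(x)|=\kappa<\infty$, then $-\Delta+V$ is purely absolutely continuous on $(C\kappa^2,\infty)$.
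\end{cor}

In the next theorem, \eqref{MC} holds with $h_1=1$, $V=0$ and $\kappa<\infty$.

\begin{thm}\label{T3}
There is a smooth complete metric of negative curvature on $\mathbb R^2$ such that, with $r$ the distance from the origin, the curvature is $-1+O(1/r)$, $\Delta r=1+O(1/r)$, and $-\Delta$ has nonempty singular continuous spectrum.
\end{thm}

Let us compare these statements with earlier work. The theorem of \cite{K13} is the case of Theorem \ref{T1}(ii) in which $V=0$, $\varrho=Cr^{-1-\delta}$, each $h_j$ is a constant or $b_j/r$, and the weights are restricted. Ito and Skibsted \cite{IS} obtained Besov space bounds and radiation conditions for more general escape functions and long-range terms. They assume that the tangential derivatives of $\Delta r$ and the rough part of the effective potential are $O(r^{-1-\delta})$, so neither set of hypotheses contains the other. On $\mathbb R^n$, integrable rates are covered by Agmon and H\"ormander \cite{AH}, and with long-range terms by Larsen \cite{La}. Absence of eigenvalues at the rate $o(1/r)$ goes back to Kato \cite{Ka}; for manifolds see \cite{K10,Liu}. The main point of Theorems \ref{T1} and \ref{T2} is that they exclude singular continuous spectrum when $\varrho$ is not integrable.

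In dimension one, Corollary \ref{C1}(ii) is due to Remling \cite{Re}; we know of no earlier proof for $n\ge2$. Kiselev \cite{Ki} proved that on the half-line $V=O(1/x)$ excludes singular continuous spectrum, while no slower rate does. Jitomirskaya and Liu \cite{JL} used his examples to construct rotationally symmetric manifolds with singular continuous spectrum and radial curvature $-1+O(w(r)/r)$, for any $w\to\infty$. They conjectured that $O(1/r)$ excludes such spectrum. Corollary \ref{C1}(i) proves this for $o(1/r)$ on convex ends, and Theorem \ref{T3} disproves the conjecture.

Sections 2--4 use Kato's energy method and the compactness argument of Eidus, as in \cite{K13}. The weighted radiation inequality is a stationary form of the $r^p$ method \cite{DR}. Its error term is not small at a single energy. We integrate it over the energy and use analyticity to obtain a differential inequality in $\Im z$, in the spirit of Mourre \cite{Mo}.

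The proof of Theorem \ref{T3} splits eigenvalues repeatedly, an idea taken from \cite{Ki}. To keep the constant in $O(1/r)$ bounded, we make each solution small in most directions by adding solutions of high angular frequency. This resembles the correction method of Bourgain and Wolff \cite{BW}. Angular concentration, produced there by lenses, also drives the recent counterexample to Simon's $L^2$ conjecture \cite{BY}.

\section{The conjugated operator $L$ and energy integrals}

This section fixes the notation for Sections 2--6 and records the basic inequalities.

Fix an admissible $I$, put $\gamma=\min\{a,1/2\}$, and let $0<\theta\le\gamma/16$. The constants $c,C>0$ depend only on $I,a,\beta_j,\theta$. Constants $C_M$ may also depend on $M$, $V$, $s$, and $\lesssim$ means $\le C_M\times$. We assume $\kappa<\kappa_0$, where $\kappa_0$ is small in terms of the constants $c,C$. We take $r_1$ so large that, for $r\ge r_1-2$, \eqref{MC} holds, $\varrho\le\kappa_0/r$, and $h_j$ is close to $\beta_j$.

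By complex conjugation it suffices to treat $z=\lambda+i\e$ with $\lambda\in I$ and $0<\e\le\e_0$, where $\e_0$ is small depending on $M$ and $V$. For a solution of $(H-z)u=f$ we write
\[
|u|_1^2=|u|^2+|\nabla u|^2,\qquad \cN^2=\int_{r<r_1+2}(|u|^2+|f|^2).
\]
By elliptic regularity, the $H^2$ norm of $u$ on $\{r<r_1+1\}$ is $\lesssim\cN$.

Call $E_j$ \emph{open} if $\beta_j^2/4<\min I$, and \emph{closed} otherwise. The end $E_1$ is open. Let $\Omega$ be the part of the open ends where $r>r_1$. On an open end we drop the index $j$ and put
\[
D=\partial_r+h/2,\qquad e=\Delta r-h,\qquad k=(z-h^2/4)^{1/2}.
\]
Then $c\le\Re k\le C$ and $c\e\le\Im k\le C\e$. Let $(\cdot,\cdot)$ and $\|\cdot\|$ denote the $L^2$ product and norm on a level surface of $r$. Let $A\ge0$ be the Laplacian of that surface, and $Q(v)=(Av,v)$. The first variation of the induced metric and \eqref{MC} give
\begin{equation}\label{var}
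\begin{split}
(v,w)'&=(Dv,w)+(v,Dw)+(ev,w),\\
Q(v)'&\le2\Re(Av,Dv)-\frac{3a}{2r}Q(v).
\end{split}
\end{equation}
The equation for $u$ becomes
\begin{equation}\label{equ}
D^2u+eDu-Au+(k^2+W_0)u=-f,\qquad W_0=-\tfrac12h'-\tfrac12eh-V .
\end{equation}

Define $\phi=\int_{r_1}^rk\,dr$ on $\Omega$. Cut it off smoothly in $r_1-2<r<r_1$, and put $\phi=0$ elsewhere. Set
\[
L=e^{-i\phi}(H-z)e^{i\phi},\qquad v=e^{-i\phi}u,\qquad F=e^{-i\phi}f .
\]
On $\Omega$, the equation $Lv=F$ reads
\begin{equation}\label{eqv}
D^2v+(2ik+e)Dv-Av+Wv=-F,\qquad W=W_0+ik'+iek .
\end{equation}
The function $W$ is holomorphic in $z$, and $|W|+|\partial_zW|\le C\varrho$. We use three energies:
\begin{gather*}
K=\|Du\|^2+(\lambda-h^2/4)\|u\|^2-Q(u),\qquad \Psi=\|Dv\|^2-Q(v),\\
\Phi=\Im\big(\bar k(Dv,v)\big)+|k|^2\|v\|^2
=\tfrac12\big(\|Dv+ikv\|^2+|k|^2\|v\|^2-\|Dv\|^2\big).
\end{gather*}

\begin{lem}\label{Len}
On an open end, for $r\ge r_1$,
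\begin{gather}
K'\ge\frac{3a}{2r}Q(u)-C(\varrho+\e)(\|u\|^2+\|Du\|^2)-2\|f\|\|Du\|,\label{K}\\
\Psi'\ge(4\Im k-\varrho)\|Dv\|^2+\frac{3a}{2r}Q(v)-2\Re(Wv+F,Dv),\label{Psi}\\
\big|\Phi'+\Im k\,(\|Dv\|^2+Q(v))\big|\le C\varrho(\|v\|^2+\|Dv\|^2)+C\|F\|\|v\|.\label{Phi}
\end{gather}
\end{lem}

\begin{proof}
For \eqref{K} and \eqref{Psi}, differentiate by \eqref{var} and substitute \eqref{equ} and \eqref{eqv}. The terms containing $A$ cancel. For \eqref{Phi}, we have
\[
(Dv,v)'=\|Dv\|^2+Q(v)-2ik(Dv,v)-(Wv+F,v).
\]
Multiply by $\bar k$ and take the imaginary part. The term $-2|k|^2\Re(Dv,v)$ cancels the main term of $(|k|^2\|v\|^2)'$, and $|k'|\le C\varrho$.
\end{proof}

\begin{lem}\label{Lcl}
Let $E_j$ be closed and $u=R(z)f$. If $\rho(r)>0$ is bounded and Lipschitz, and $0\le\rho'\le\rho/r$, then
\[
\int_{E_j}\rho|u|_1^2\le C\int\rho|f||u|+C_M\rho(r_1)\cN^2 .
\]
\end{lem}

\begin{proof}
Let $w$ be supported in $E_j\cap\{r>r_1\}$. Expanding $\int|\partial_rw+\beta_jw/2|^2\ge0$ gives $\int|\nabla w|^2\ge\int(\beta_j\Delta r/2-\beta_j^2/4)|w|^2$. Hence $\int|\nabla w|^2+(V-\lambda)|w|^2\ge c\int|w|_1^2$. Take $w=\chi\rho^{1/2}u$, where $\chi$ cuts off to $r>r_1$. For this $w$, the left side equals $\Re\int\chi^2\rho f\bar u+\int|\nabla(\chi\rho^{1/2})|^2|u|^2$. For $r>r_1+1$ the last integrand is at most $r^{-2}\rho|u|^2$, and it is absorbed.
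\end{proof}

\section{A uniqueness theorem}

We need the following form of Kato's theorem. As in \cite{Da}, the proof uses a Carleman weight which is constant near infinity.

\begin{prop}\label{Pun}
Let $\lambda\in I$ and $\nu=\theta/2$. If $(H-\lambda)u=0$ on $M$ and $\int_{E_1}r^{\nu-1}|u|_1^2<\infty$, then $u=0$. If $\kappa=0$, this holds for every $\lambda>\beta_1^2/4$.
\end{prop}

\begin{proof}
We work only on $E_1$, so the last assertion follows from the same proof. For small $\delta>0$ and large $t$, put
\[
\tau(r)=\big((t/r)^\delta-1\big)_+^2,\qquad y=e^{\int\tau}u,\qquad
K_t=\|Dy\|^2+(k^2+\tau^2)\|y\|^2-Q(y).
\]
Then $D^2y+(e-2\tau)Dy-Ay+(k^2+\tau^2-\tau'-e\tau+W_0)y=0$, so
\begin{align*}
K_t'\ge{}&4\tau\|Dy\|^2-2|\tau'|\|y\|\|Dy\|+2\tau\tau'\|y\|^2+\frac{3a}{2r}Q(y)\\
&-C\varrho\big(\|Dy\|^2+(1+\tau^2)\|y\|^2\big).
\end{align*}
Where $\tau>0$ we have $\tau'^2/\tau\le8\delta^2r^{-2}(1+\tau)$ and $|2\tau\tau'|\le8\delta r^{-1}(1+\tau^2)$. Thus $(r^\nu K_t)'\ge0$ for $r\ge r_1$ and all $t$, if $\delta$ and $\kappa_0$ are small.

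Suppose that $\|u\|\neq0$ at some $r_2>r_1$. Since $\tau(r_2)\to\infty$ as $t\to\infty$, we have $K_t(r_2)>0$ for large $t$. For $r\ge t$, $K_t$ is a positive constant multiple of $K$. Hence $r^\nu K$ is bounded below by a positive constant for large $r$. This contradicts $\int r^{\nu-1}|K|\,dr<\infty$. So $u$ vanishes far out on $E_1$, and $u=0$ by unique continuation.
\end{proof}

\section{A priori estimates of $u$ and $v$}

In this section $f\in L^2$ and $u=R(z)f$. We bound $u$ with an arbitrarily small power loss in $\e$, and then we bound $v$.

The imaginary and real parts of $\int f\bar u$ give
\begin{equation}\label{en}
\e\int|u|_1^2\le C\int|f||u|+C_M\e\cN^2 .
\end{equation}

\begin{lem}\label{LT}
For $\nu\in\{\theta,\theta/2\}$ and $T\ge r_1+2$,
\[
\int_{r<T}\Big(\frac rT\Big)^{\nu}\frac{|u|_1^2}r\le C\int|f||u|_1+C\int_{r>T}\varrho|u|_1^2+C_M(T^{-\nu}+\e)\cN^2 .
\]
\end{lem}

\begin{proof}
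Let $\rho=\min\{r/T,1\}^\nu$. On an open end, \eqref{K} gives, for $r_1<r<T$,
\[
(\rho K)'\ge\frac{c\rho}r\big(\|u\|^2+\|Du\|^2+Q(u)\big)-C\e(\|u\|^2+\|Du\|^2)-2\|f\|\|Du\|.
\]
For $r>T$ use \eqref{K} itself. Integrate, noting that $K$ is integrable and $|K(r_1)|\lesssim\cN^2$, and apply \eqref{en}. On closed ends use Lemma \ref{Lcl}.
\end{proof}

Put $\sigma_\nu=\e\max\{1,(\e r)^{\nu-1}\}$.

\begin{prop}\label{Pu}
We have $\int\sigma_\theta|u|_1^2\le C\int\sigma_\theta^{-1}|f|^2$. In particular,
\begin{equation}\label{loss}
\|R(z)f\|_{-1/2}\le C\e^{-\theta}\|f\|_{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Lemma \ref{LT} with $T=1/\e$, together with \eqref{en}, gives
\begin{equation}\label{sig}
\int\sigma_\nu|u|_1^2\le C\int\sigma_\nu^{-1}|f|^2+C_M\e^\nu\cN^2 .
\end{equation}
We claim that $\cN^2\lesssim\e^{-\nu}\int\sigma_\nu^{-1}|f|^2$ for $\nu=\theta/2$ and small $\e$. Otherwise there is a sequence with $\e\to0$, $\cN=1$ and $\e^{-\nu}\int\sigma_\nu^{-1}|f|^2\to0$. Then $f\to0$ in $L^2_{\rm loc}$, and $\int_{r<1/\e}r^{\nu-1}|u|_1^2\lesssim1$ by \eqref{sig}. A subsequence converges in $H^1_{\rm loc}$ to a nonzero solution of the kind excluded by Proposition \ref{Pun}.

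Insert the claim in \eqref{sig} with $\nu=\theta$. Since $\sigma_{\theta/2}\ge\sigma_\theta$, the last term is at most $C_M\e^{\theta/2}\int\sigma_\theta^{-1}|f|^2$, and $C_M\e^{\theta/2}\le1$ for small $\e$. Finally, \eqref{loss} follows from $\sigma_\theta\ge\e^\theta/r$.
\end{proof}

Define
\[
(\alpha,\alpha^*)=\begin{cases}\big(\e(\e r)^{\theta-1},\ \e^{-1}(\e r)^{1-\theta}\big)&\text{if }\e r\le1,\\
\big(\e(\e r)^{\gamma-2},\ \e^{-1}(\e r)^{\gamma}\big)&\text{if }\e r\ge1.\end{cases}
\]

\begin{prop}\label{Pv}
We have
\[
\int\alpha|v|^2+\e\int_{\Omega\cap\{r>1/\e\}}(\e r)^{\gamma-1}|Dv|^2\le C\int\alpha^*|F|^2 .
\]
\end{prop}

\begin{proof}
By truncation and Fatou's lemma, we may assume that $f$ has compact support. Note that $\int\sigma_\theta^{-1}|f|^2\le C\int\alpha^*|F|^2$. So Proposition \ref{Pu} handles the closed ends and the region $r\le2b/\e$, for any fixed $b\ge1$, since $|e^{\pm i\phi}|$ is bounded there.

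On an open end, \eqref{Phi} and the second formula for $\Phi$ show that $e^{-2\Im\phi}\Phi$ is nonincreasing for large $r$. It is also integrable, because $u\in H^1$. Hence $\Phi\ge0$ for large $r$. Next, $2\Phi\ge|k|^2\|v\|^2-\|Dv\|^2$. Thus, if $b$ is large and $r\ge b/\e$, \eqref{Phi} gives
\[
-\big((\e r)^{\gamma-1}\Phi\big)'\ge c\alpha\|v\|^2+c\e(\e r)^{\gamma-1}\|Dv\|^2-C\alpha^*\|F\|^2 .
\]
Integrate from $r_2$ to infinity and average over $r_2\in[b/\e,2b/\e]$. The average of $|\Phi(r_2)|$ is at most $C\int\sigma_\theta|u|_1^2$.
\end{proof}

\section{Estimate of $|Du-iku|$ in the mean}

This section contains the main step of Theorem \ref{T1}(i). Since $Du-iku=e^{i\phi}Dv$ on $\Omega$, the quantity $Dv$ measures the failure of the radiation condition. We show that it is small on average over $\lambda$.

\begin{prop}\label{Pmean}
Let $T\ge r_1+2$ and $\e\le\e_1:=\min\{\e_0,1/T\}$. If $f$ is supported in $\{r\le T\}$ and $\|f\|_0=1$, then
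\[
\int_I\|1_{r\le T}R(\lambda+i\e)^2f\|_0^2\,d\lambda\lesssim\e^{\gamma-2-3\theta}T^4 .
\]
\end{prop}

\begin{proof}
Proposition \ref{Pv} gives
\begin{equation}\label{ap}
\int\alpha|v|^2\lesssim\e^{-\theta}T,\qquad\cN^2\lesssim\e^{-2\theta}T .
\end{equation}
Put $\xi=(\e+1/r)r^\gamma$. Considering $\e r\le1$ and $\e r\ge1$ separately, one checks that
\begin{equation}\label{wt}
\alpha^*\le\e^{\gamma-2}\xi,\qquad r^{2\gamma-2}\xi^{-1}\le\e^{-\gamma}\alpha,\qquad r^{-2}\alpha^*\le\e^{-2\theta}\alpha .
\end{equation}
Define
\[
X(z)=\int_\Omega\xi|Dv|^2,\qquad B(z)=\int_\Omega r^\gamma Wv\,\overline{Dv}.
\]

\emph{Step 1: bounds at a single energy.} By \eqref{Psi},
\[
(r^\gamma\Psi)'\ge c\,\xi\|Dv\|^2-2r^\gamma\Re(Wv+F,Dv).
\]
By Proposition \ref{Pv}, $r^\gamma\|Dv\|^2\to0$ along a sequence $r\to\infty$. Integrate up to these radii. The Cauchy--Schwarz inequality, \eqref{ap} and \eqref{wt} give the first estimate below. Keeping the term $B$ intact then gives the second:
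\begin{equation}\label{XB}
X+|B|\lesssim\e^{-\gamma-\theta}T^2,\qquad X\le C|B|+C_M\e^{-2\theta}T^2 .
\end{equation}

\emph{Step 2: the derivative in $z$.} Let a dot denote $\partial_z$. Then $L\dot v=F_1$, where $F_1=\dot F-\dot Lv$. The function $e^{i\phi}\dot v=R(z)u-i\dot\phi u$ belongs to $L^2$, because $|\dot\phi|\le Cr$ and $u$ decays exponentially on $\Omega$ by \eqref{ap}. On $\Omega$,
\[
F_1=\dot F+2i\dot k\,Dv+\dot Wv,\qquad|\dot F|\le CT|F| .
\]
For $r\le r_1$ we have $|F_1|\lesssim|f|+|u|_1$. On closed ends $F_1=u$. There $\alpha^*\le\e^{-\theta}r$, and $\int r|u|^2\lesssim T+\cN^2$ by Lemma \ref{Lcl} with $\rho=\min\{r,t\}$, $t\to\infty$. Thus \eqref{ap} and \eqref{wt} bound $\int\alpha^*|F_1|^2$, and Proposition \ref{Pv} applied to $\dot v$ yields
\begin{equation}\label{dot}
\int\alpha|\dot v|^2\le C\e^{\gamma-2}X+C_M\e^{-3\theta}T^3 .
\end{equation}

\emph{Step 3: integration over $\lambda$.} If $w_1,w_2$ are holomorphic in $z$, then
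\[
\partial_\e(w_1\bar w_2)=2i\dot w_1\bar w_2-i\partial_\lambda(w_1\bar w_2).
\]
Take $w_1=Wv$ and $w_2=Dv$. We obtain
\begin{equation}\label{CR}
\frac d{d\e}\int_IB\,d\lambda=2i\int_IB^\sharp\,d\lambda-i\big[B\big]_{\partial I},\qquad
B^\sharp=\int_\Omega r^\gamma(W\dot v+\dot Wv)\overline{Dv}.
\end{equation}
This is understood in integrated form in $\e$. It is proved first with $\Omega$ truncated, and then by dominated convergence. By \eqref{wt}, \eqref{ap} and \eqref{dot},
\[
|B^\sharp|\le C\kappa_0\e^{-\gamma/2}\Big(\int\alpha(|\dot v|^2+|v|^2)\Big)^{1/2}X^{1/2}
\le\frac{C\kappa_0}{\e}X+C_M\e^{1-\gamma-3\theta}T^3 .
\]
The endpoint term in \eqref{CR} is $\lesssim\e^{-\gamma-\theta}T^2$, which is integrable in $\e$. Also $|B|\lesssim T^3$ at $\e=\e_1$. Therefore $\mathcal X(\e)=\int_IX\,d\lambda$ satisfies, by \eqref{XB},
\[
\mathcal X(\e)\le C_M\e^{-2\theta}T^3+C\kappa_0\int_\e^{\e_1}\mathcal X(t)\,\frac{dt}t .
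\]
The constant $C$ does not depend on $\kappa_0$, so we may assume $C\kappa_0\le\theta$. Gronwall's inequality gives $\mathcal X(\e)\lesssim\e^{-2\theta}T^3$.

Insert this in \eqref{dot}. The proposition follows, since $R(z)^2f=e^{i\phi}(\dot v+i\dot\phi v)$ and $\alpha\ge\e^\theta/T$ for $r\le T$.
\end{proof}

\section{The proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Let $c_1=\frac\gamma{16}\min\{1,s-\frac12\}$ and $\theta=c_1/p$. For $\|f\|_s=1$, put
\[
m_\e(\lambda)=\sup_{\e/2\le t\le\e}\|R(\lambda+it)f-R(\lambda+i\e)f\|_{-s}.
\]
Cut off at $T=\e^{-\gamma/8}$ on both sides of the resolvents. Integrate Proposition \ref{Pmean} in $t$, and use \eqref{loss} for the remaining terms. This gives
\[
\|m_\e\|_{L^2(I)}\lesssim\e^{\gamma/2-3\theta/2}T^2+\e^{-\theta}T^{1/2-s}\lesssim\e^{c_1}.
\]
Also $\sup_Im_\e\lesssim\e^{-\theta}$ by \eqref{loss}. Hence $\|m_\e\|_{L^p(I)}\lesssim\e^{c_1/p}$. Summing over $\e,\e/2,\e/4,\dots$ proves the convergence almost everywhere and the estimate.
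\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
Here $\kappa=0$ and $\sum_l2^l\varrho(2^l)<\infty$. Put
\[
b(T)=\sup_{t\ge T}\ t^{-1}\int_{r<t}|u|_1^2 .
\]
Then $\int_{r>T}\varrho|u|_1^2\le o(1)\,b(T)$ as $T\to\infty$. Apply Lemma \ref{LT} with each $t\ge T$ and absorb this term. For $T\ge T_0$ and $\nu=\theta/2$, we obtain
\[
b(T)+\int_{r<T}\Big(\frac rT\Big)^\nu\frac{|u|_1^2}r\lesssim\int|f||u|_1+(T^{-\nu}+\e)\cN^2 .
\]
Since $\int|f||u|_1\lesssim\|f\|_sb(T_0)^{1/2}$, it follows that $b(T_0)\lesssim\|f\|_s^2+\cN^2$. A sequence with $\e\to0$, $\cN=1$ and $\|f\|_s\to0$ would have a nonzero limit with $\int r^{\nu-1}|u|_1^2<\infty$. Proposition \ref{Pun} excludes this. Thus $b(T_0)+\cN^2\lesssim\|f\|_s^2$.

Let $\|f\|_s\le1$ and $\rho=\min\{r/T,1\}^\theta$. Integrate $(\rho e^{-2\Im\phi}\Psi)'$, using \eqref{Psi}. The terms containing $\Im k$ are nonnegative, so
\[
\frac1T\int_{\Omega\cap\{r<T\}}|Du-iku|^2\lesssim T^{-\theta}+\int\rho\,\big(\varrho|u|_1^2+|f||u|_1\big).
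\]
By a dyadic decomposition, the right side tends to $0$ as $T\to\infty$, uniformly in $f$ and $z$. On closed ends, $\int|u|_1^2\lesssim1$ by Lemma \ref{Lcl}.

Let also $u_1=R(z_1)f_1$ with $\|f_1\|_s\le1$, and let $\chi(r)$ cut off between $T/2$ and $T$. Green's formula gives
\[
\int\chi(fu_1-uf_1)=(z_1-z)\int\chi uu_1+\int\chi'(u_1\partial_ru-u\,\partial_ru_1).
\]
On $\Omega$, the last bracket equals $u_1(Du-iku)-u(Du_1-ik_1u_1)+i(k-k_1)uu_1$, where $k_1$ belongs to $z_1$. Since $\int uf_1=\int fR(z)f_1$, we conclude that
\[
\|R(z)-R(z_1)\|_{L^2_s\to L^2_{-s}}\lesssim T|z-z_1|+o(1),
\]
where $o(1)\to0$ uniformly as $T\to\infty$. Hence $R(z)$ is uniformly continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Theorem \ref{T1}(i) with $s=1$ and $p=2$ shows that $\int f\,\overline{R(\lambda+i\e)f}$ is bounded in $L^2(I)$ as $\e\downarrow0$, for a dense set of $f$. This implies absolute continuity \cite[Theorem XIII.20]{RS}. If $\kappa=0$, only the points $\beta_j^2/4>\beta_1^2/4$ remain, and they are not eigenvalues by Proposition \ref{Pun}.
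\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
(i) By the Riccati equation, the largest and the smallest principal curvature $\mu\ge0$ satisfy $(\mu-c_j)'=-(\mu+c_j)(\mu-c_j)+o(1/r)$ almost everywhere along each ray. Hence $\mu=c_j+o(1/r)$ uniformly, and \eqref{MC} holds with $\kappa=0$.

(ii) The operator $t^{-2}(-\Delta+V)$ is unitarily equivalent to $-\Delta+t^{-2}V(x/t)$, for which $\kappa$ is replaced by $\kappa/t$. Apply Theorem \ref{T2} with $I=[1,4]$ and $h=(n-1)/r$, for every $t>\kappa/\kappa_0$.
\end{proof}

\section{Outward continuation of solutions on a surface}

We turn to Theorem \ref{T3}, with new notation. This section constructs two ways of continuing approximate solutions to larger discs.

In polar coordinates $(r,\omega)$ on $\mathbb R^2$, consider
\[
g=dr^2+j(r)^2e^{2q(r,\omega)}d\omega^2,\qquad H=-\Delta .
\]
Here $j=\sinh r$ near $0$, $j=e^r$ for $r\ge2$, and $j''>0$ for $r>0$. The smooth function $q$ satisfies
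\begin{equation}\label{q}
q=0\ \text{ for }r\le r_0,\qquad|q|+|q'|+|q''|\le C_0/r ,
\end{equation}
where primes denote $\partial_r$. For $r\ge2$ we have $\Delta r=1+q'$, and the curvature is $-(1+q')^2-q''$. So for large $r_0$, the metric has all the geometric properties in Theorem \ref{T3}.

Write $\lambda=\frac14+k^2$, $B(R)=\{r<R\}$, and $y=e^{r/2}u$ for $r\ge2$. The equation $Hu=\lambda u$ becomes
\begin{equation}\label{y}
y''+q'y'+(k^2-q'/2)y=-e^{-2r-q}\partial_\omega(e^{-q}\partial_\omega y).
\end{equation}
The ordinary differential equation obtained by dropping the right side is called the \emph{frozen equation}.

Two absolute constants $J$ and $t_*$ will be fixed in Lemma \ref{Ldec}. They determine $C_0$ and two large exponents $\ell,\ell_1$. The radius $r_0$ is chosen last. Unless indicated, constants do not depend on $r_0$ or on the number of solutions considered.

\begin{lem}\label{Lsol}
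There is $\ell=\ell(C_0)\ge2$ with the following property. If $r_0$ is large, $R\ge r_0$ and $\operatorname{dist}(k,[1,2])<R^{-\ell}$, then the problem
\[
(H-\lambda)u=f\ \text{ in }B(R),\qquad y'=iky\ \text{ at }r=R
\]
has a unique solution. It is holomorphic in $k$, and $\|u\|_{H^1}+\|y(R,\cdot)\|_{L^2}\le R^\ell\|f\|_{L^2}$.
\end{lem}

\begin{proof}
First let $k$ be real. Green's formula gives $k\int_{r=R}|u|^2\le\|f\|_{L^2}\|u\|_{L^2}$. So the energy $K$ of Section 2, with $h=1$, satisfies $K(R)\le4\|f\|_{L^2}\|u\|_{L^2}$. Now $\nabla dr\ge\frac12(g-dr\otimes dr)$. Hence the computation of \eqref{K} gives, for a large $\nu=\nu(C_0)\ge4$ and $r\ge r_1(\nu)$,
\[
(r^\nu K)'\ge r^{\nu-1}\big(\|u\|^2+\|Du\|^2+Q(u)\big)-Cr^{\nu+1}\|f\|^2 .
\]
Therefore
\[
\int_{r_1<r<R}r^{\nu-1}|u|_1^2\le C\big(R^\nu\|f\|_{L^2}\|u\|_{L^2}+R^{\nu+1}\|f\|_{L^2}^2+\cN^2\big).
\]
Cut $u$ off in $r_0-1<r<r_0$, and apply Theorem \ref{T1}(ii) with $s=1$ to the metric with $q=0$. This gives
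\[
\cN^2\le Cr_0^2\Big(\|f\|_{L^2}^2+\int_{r_0-1<r<r_0}|u|_1^2\Big).
\]
For large $r_0$ the last integral is absorbed. Thus $\|u\|_{H^1}\le CR^\nu\|f\|_{L^2}$, and the solution exists by the Fredholm alternative.

For complex $k$ near a real $k'$, substitute $u=e^{i(k-k')r}\tilde u$, with $r$ smoothed near the origin. This turns the problem into the one for $k'$, perturbed by a first order operator of size $O(|k-k'|)$. A Neumann series finishes the proof.
\end{proof}

The \emph{data} of $u$ at a given radius is the vector $(y,-y'/k)$. For real $k$ we identify it with the complex number $y-iy'/k$. Let $\cR(t)$ be the rotation through the angle $t$. When $q=0$, the frozen equation transports data over a distance $t$ by $\cR(kt)$.

\begin{defi}
Let $R\ge r_0$. A \emph{wave of radius $R$ and centre $k_*\in(1,2)$} is a holomorphic family $\psi(k)\in H^2(B(R))$, $|k-k_*|<R^{-\ell}$, which is real for real $k$ and has the following properties.
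\begin{itemize}
\item[(a)] $\|(H-\lambda)\psi\|_{L^2}\le e^{-R}$ and $\|\psi\|_{L^2}\le R^{\ell_1+1}$.
\item[(b)] For $R/50\le r\le R$, we have $q=0$ and $(H-\lambda)\psi=0$, and $\psi$ is a trigonometric polynomial in $\omega$ of degree at most $e^{R/50}$.
\item[(c)] The data $G(\omega,k)$ at $r=R$ satisfies $|G|\le R^{\ell_1}$. At $k=k_*$ it satisfies $|G|\ge R^{-\ell_1}$ and $\det(G,\partial_kG)\ge\frac12R|G|^2$.
\end{itemize}
\end{defi}

The regular radial solutions for $q=0$ are waves of radius $r_0$. Indeed $G=\cR(kr_0)G_0(k)$ with $G_0\ne0$ independent of $r_0$.

The next lemma removes the errors made when a wave is continued. Let $\Pi$ be the projection onto angular frequencies at most $e^{1.3R}$.

\begin{lem}\label{Lcor}
Suppose $q=0$ for $1.1R\le r\le100R$. Let $\psi^0(k)\in H^2(B(2R))$ be holomorphic for $|k-k_*|<(2R)^{-\ell}$ and real for real $k$, with $\|(H-\lambda)\psi^0\|_{L^2}\le2e^{-R}$. Assume that its $L^2$ norm and its data at $2R$ are bounded by a fixed power of $R$, and that $(1-\Pi)$ of its data is $O(e^{-R/2})$ for $1.1R\le r\le2R$. Continue $\psi^0$ to $B(100R)$ by the frozen equation.

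Then there is a holomorphic family $\psi^+$, real for real $k$, which satisfies {\rm(b)} and the first bound of {\rm(a)} with radius $100R$. It differs from $\psi^0$ by $O(e^{-R/4})$, both in $L^2$ and, uniformly in $\omega$, in the data at $100R$.
\end{lem}

\begin{proof}
Solve $(H-\lambda)u=-(H-\lambda)\psi^0$ on $B(2R)$ by Lemma \ref{Lsol}, and add $\frac12(u(k)+\overline{u(\bar k)})$ to $\psi^0$. The result is an exact solution. The correction and its data at $2R$ have $L^2$ norms $O(R^\ell e^{-R})$.

For $r\ge1.1R$ the Fourier modes decouple: $y_n''=(n^2e^{-2r}-k^2)y_n$. If $|n|>e^{1.3R}$, the coefficient has real part at least $e^{R/10}/2$ on $[1.1R,1.25R]$. By the energy estimate with an exponential weight, the sum of these modes is $O(e^{-200R})$ in $H^1$ on $[1.15R,1.2R]$. Cut them off there. Continue the other modes to $100R$ by their exact equations. This defines $\psi^+$.

The coefficient $n^2e^{-2r}$ of a retained mode has integral at most $e^{-1.4R}$ over $[2R,\infty)$. Passing from $L^2$ to $L^\infty$ on the range of $\Pi$ costs a factor $O(e^{0.65R})$. The stated error bounds follow.
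\end{proof}

A \emph{step} replaces a wave $\psi$ of radius $R$ by a wave $\psi^+$ of radius $100R$ with the same centre, whose data we call $G^+$. Extending $\psi$ by zero, we will always have
\begin{equation}\label{inc}
\|\psi^+-\psi\|_{L^2}\le CR^{1/2}\|G\|_{L^2}+O(e^{-R/4}),\qquad
\|\psi^+-\psi\|_{L^2(B(R/2))}=O(e^{-R/4}).
\end{equation}
In both lemmas below, $N\le R^{1/4}$.

\begin{lem}[damping step]\label{Ldamp}
Let $k_1,\dots,k_N\in(1,2)$ be distinct. Let $S_i(\omega)$ be real symmetric traceless $2\times2$ matrices, with $\sum\|S_i\|\le3t_*$ and Lipschitz constants at most $e^{R/40}$. Then $q$ can be continued to $r\le100R$, with $C_0$ depending only on $t_*$, so that every wave of radius $R$ admits a step with
\[
G^+=T(\omega,k)G+O(e^{-R/4}).
\]
Here $T$ is the transfer matrix of the frozen equation. Up to $O(e^{-R/4})$ in $L^2$, $\psi^+$ is the continuation of $\psi$ by that equation. For real $k$, we have $\det T=1$, $\|\partial_k^lT\|\le CR^l$ for $l\le3$, and
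\begin{equation}\label{mono}
97R|TZ|^2\le\det(TZ,\partial_kT\,Z)\le CR|Z|^2\qquad(Z\in\mathbb R^2).
\end{equation}
If moreover every $k_i\neq k$ is at distance at least $\tau\in(0,1]$ from $k$, then
\begin{equation}\label{av}
T(\omega,k)=\cR(99kR)\big(e^{S}+O(1/(\tau R))\big),
\end{equation}
where $S=S_i(\omega)$ if $k=k_i$, and $S=0$ otherwise.
\end{lem}

\begin{proof}
Mollify $S_i$ at the scale $e^{-R/20}$. This changes it by $O(e^{-R/40})$ and keeps the bound on $\sum\|S_i\|$. In complex notation, the mollified matrix is a map $Z\mapsto c_i(\omega)\bar Z$. Fix $b\in C_0^\infty(1,1.1)$ with $\int b=1$, and put
\[
q=\frac1R\,b\Big(\frac rR\Big)\sum_i\Re\Big(\frac{4c_i(\omega)}{1+2ik_i}\,e^{2ik_i(r-R)}\Big).
\]
For $\tilde y=e^{q/2}y$, the frozen equation is $\tilde y''+(k^2-U)\tilde y=0$, where
\[
U=\frac{q''+q'}2+\frac{q'^2}4=\frac1R\,b\Big(\frac rR\Big)\sum_i\Re\big(4ik_ic_ie^{2ik_i(r-R)}\big)+O(R^{-2}).
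\]
The amplitude $F=e^{-ik(r-R)}(\tilde y-i\tilde y'/k)$ satisfies
\[
F'=\frac U{2ik}\big(F+e^{-2ik(r-R)}\bar F\big).
\]
Hence $T$ and $T^{-1}$ are bounded, also when $|\Im k|\le1/R$, and Cauchy's estimates bound $\partial_k^lT$. If $k=k_i$, the only nonoscillating term of order $1/R$ on the right is $R^{-1}b(r/R)c_i\bar F$. Otherwise there is none. The other terms have frequency at least $\tau$, and integration by parts gives \eqref{av}.

The identity $(\tilde y'\partial_k\tilde y-\tilde y\,\partial_k\tilde y')'=2k\tilde y^2$ gives
\[
\det(TZ,\partial_kT\,Z)=2\int_R^{100R}\tilde y^2\,dr+O(|Z|^2).
\]
Since $q=0$ beyond $2R$, this implies \eqref{mono}.

Continue $\psi$ to $2R$ by the frozen equation. The first two $\omega$-derivatives of $q$, $y$ and $y'$ are $O(e^{R/5})$. So the right side of \eqref{y} is $O(e^{-1.5R})$, and Lemma \ref{Lcor} applies. This gives $\psi^+$ and \eqref{inc}.

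The size bounds in (a) and (c) hold if $\ell_1$ is large, because $T^{\pm1}$ are bounded. By Cauchy's estimates, the error in $\partial_kG^+$ is exponentially small. Up to such an error,
\[
\det(G^+,\partial_kG^+)=\det(G,\partial_kG)+\det(TG,\partial_kT\,G).
\]
So \eqref{mono} gives the last condition of (c).
\end{proof}

\begin{lem}[multiplier step]\label{Lmul}
Given $N$ waves of radius $R$ with centres $k_i$, put $q=0$ for $R\le r\le100R$. There are integers $n_{ilj}\ge e^R$, for $i\le N$, $l=1,2$ and $j\le J$, any two of which differ by a factor at least $R$, such that the $i$-th wave admits a step with
\[
|G_i^+|\le2\max\{P_{i1},P_{i2}\}\,|G_i|\quad\text{at }k=k_i,\qquad
P_{il}=\prod_{j=1}^J\big(1+\tfrac12\cos n_{ilj}\omega\big).
\]
\end{lem}

\begin{proof}
Let $\mathcal K_{ik}$ be the Macdonald function. Then $\mathcal K_{ik}(|n|e^{-r})e^{in\omega}$ solves \eqref{y} with $q=0$, and $\mathcal K_{ik}$ is real for real $k$. We use its classical asymptotics, which may be differentiated in $r$:
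\[
\mathcal K_{ik}(|n|e^{-r})=\begin{cases}O\big(\exp(-|n|e^{-r}/2)\big),&|n|e^{-r}\ge1,\\
\Re\big(c(k)|n|^{-ik}e^{ikr}\big)+O(n^2e^{-2r}),&|n|e^{-r}\le1.\end{cases}
\]
Here $c(k)=2^{ik}\Gamma(ik)\neq0$. Formulas written for real $k$ are continued holomorphically, in each real component.

Choose $n_{ilj}\in[e^R,e^{R+\sqrt R}]$, separated as stated, such that
\[
\frac{c(k_i)}{|c(k_i)|}\Big(\frac{e^R}{n_{ilj}}\Big)^{ik_i}=\begin{cases}1+O(1/R),&l=1,\\ \sqrt{-1}+O(1/R),&l=2.\end{cases}
\]
This is possible because the left side runs through the unit circle when $\log n_{ilj}$ increases by $2\pi/k_i$.

Fix $i$ and drop it from the notation, writing $k_*$ for the centre. Let $G^1,G^2$ be the components of $G(\omega,k)$, and let $d_n(k)$ be the Fourier coefficients of $\sum_lG^l(P_l-1)$. They vanish unless $e^R/4\le|n|\le4e^{R+\sqrt R}$. Continue $\psi$ to $2R$ by the frozen equation, and add to $y$ the function
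\[
y^\sharp=|c(k_*)|^{-1}\sum_nd_n(k)\,\mathcal K_{ik}(|n|e^{-r})e^{in\omega},
\]
cut off near $r=R/2$. There $y^\sharp$ is doubly exponentially small. So Lemma \ref{Lcor} applies, and \eqref{inc} holds by Parseval's identity.

If $n$ is a frequency of $P_l-1$ and $n'$ is one of $G$, then $|n+n'|^{-ik}=|n|^{-ik}+O(e^{-0.9R})$. Consequently
\[
G^+=\cR(99kR)\,B\,G+O(e^{-R/4}),
\]
where the $l$-th column of the matrix $B-1$ is
\[
\sum_{n>0}2\widehat P_l(n)\cos n\omega\ \frac{c(k)}{|c(k_*)|}\Big(\frac{e^R}n\Big)^{ik}.
\]
Each $n$ occurring here equals $n_{lj}(1+O(1/R))$ for some $j$. Hence $B$ is bounded, and at $k=k_*$,
\[
B=\operatorname{diag}(P_1,P_2)+O(1/R),\qquad\partial_kB=O(\sqrt R).
\]
As $P_l\ge2^{-J}$, this gives the bound on $|G^+|$ and the size bounds in (a) and (c). Finally, at $k=k_*$,
\[
\det(G^+,\partial_kG^+)=99R|BG|^2+\det B\,\det(G,\partial_kG)+O(\sqrt R\,|G|^2),
\]
which gives the last condition of (c).
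\end{proof}

Both proofs leave a margin. The new wave is defined on a disc at least twice as large as required. The lower bounds in (c) hold with a fixed factor to spare. By Cauchy's estimates, a wave of radius $R$ produced by a step therefore remains a wave if its centre is moved by $R^{-\ell_2}$, for any sufficiently large fixed $\ell_2$.

\section{The proof of Theorem \ref{T3}}

We first make any finite number of waves decay, with $C_0$ independent of their number. Then we split one eigenvalue into two.

A \emph{round} is a damping step followed by a multiplier step. It takes the radius from $R$ to $\Lambda R$, where $\Lambda=10^4$. A wave may skip the multiplier step; it is then continued by Lemma \ref{Ldamp} with all $S_i=0$. Unless $k$ is displayed, a wave is evaluated at its centre.

\begin{lem}[decay]\label{Ldec}
There are absolute constants $J$, $t_*$ and $L$ with the following property. Suppose that $N\ge3$ waves of radius $R_*\ge N^4$ have centres at mutual distance at least $L/R_*$. Then there is a rule for the subsequent rounds, with $\sum\|S_i\|\le2t_*$, such that at the start $R$ of each round
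\begin{equation}\label{dec}
\sum_i\|G_i(R)\|_{L^2}^2\le C_N\Big(\frac{R_*}R\Big)^2\sum_i\|G_i(R_*)\|_{L^2}^2 .
\end{equation}
This remains true if the damping steps use one further, equally separated frequency with an arbitrary matrix $\|S\|\le t_*$ allowed by Lemma \ref{Ldamp}.
\end{lem}

\begin{proof}
Let $a_i(\omega)=|G_i|$, and let $a_*(\omega)$ be the third largest of these numbers. Choose $S_i$ by
\[
S_iG_i=-t_iG_i,\qquad t_i=\min\{t_*,\log^+(a_i/a_*)\}.
\]
For each $\omega$, at most two $S_i$ are nonzero. The Lipschitz bound follows from (b), (c) and Bernstein's inequality. Let $a_i'$ and $a_i''$ be the values after the two steps. If $L$ is large in terms of $t_*$, then \eqref{av} and Lemma \ref{Lmul} give
\[
a_i'\le2e^{-t_i}a_i\le2\max\{a_*,e^{-t_*}a_i\},\qquad a_i''\le2\max\{P_{i1},P_{i2}\}\,a_i'.
\]
Put
\[
\Xi=\sum_{i<j<l}(a_ia_ja_l)^{2/3}\ge a_*^2,\qquad
\rho=\frac1{2\pi}\int_0^{2\pi}\big(1+\tfrac12\cos\omega\big)^{2/3}d\omega .
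\]
By strict concavity, $\rho<1$. If $w>0$ and $\log w$ has Lipschitz constant $O(n/R)$, then integration over each period gives
\[
\int w\,\big(1+\tfrac12\cos n\omega\big)^{2/3}d\omega\le\big(1+O(1/R)\big)\rho\int w\,d\omega .
\]
Use $\max\{P_{i1},P_{i2}\}^{2/3}\le P_{i1}^{2/3}+P_{i2}^{2/3}$. Each term of $\Xi''$ is then bounded by eight products, each containing $3J$ factors with distinct frequencies. Remove these factors one at a time, starting with the highest frequency. By (b) and (c), $\log a_i'$ varies slowly enough for this. We obtain
\[
\int\Xi''\le256\rho^{3J}\int\Xi,\qquad
\sum_ia_i''^2\le4^{J+2}\Big(N\,\Xi+e^{-2t_*}\sum_ia_i^2\Big).
\]
Fix $J$ with $256\rho^{3J}\le\Lambda^{-2}/2$, and then $t_*$ with $4^{J+2}e^{-2t_*}\le\Lambda^{-3}$. The quantity
\[
\int\Big(\Xi+\frac1{2\cdot4^{J+2}N\Lambda^2}\sum_ia_i^2\Big)d\omega
\]
is then multiplied by at most $\Lambda^{-2}$ in each round. Since $\Xi\le C_N\sum a_i^2$, \eqref{dec} follows.
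\end{proof}

If this rule is followed forever, we obtain a metric satisfying \eqref{q}. By \eqref{inc} and \eqref{dec}, the waves converge in $L^2$, and by (a) their limits $\psi_i$ are real solutions of $H\psi_i=(\frac14+k_i^2)\psi_i$. We identify the $L^2$ spaces of different metrics by $u\mapsto e^{q/2}u$.

\begin{prop}[splitting]\label{Pspl}
Suppose that $N\ge4$ waves follow the rule of Lemma \ref{Ldec} forever, with limits $\psi_1,\dots,\psi_N$. Let $R_*$ be the starting radius of a sufficiently late round. The construction can be changed beyond $R_*$ so that eventually $N+1$ waves follow the rule, with centres $k_1\pm\eta,k_2,\dots,k_N$. As $R_*\to\infty$, we have $\eta\to0$, and the new limits $\psi_\pm,\tilde\psi_2,\dots,\tilde\psi_N$ satisfy
\[
\tilde\psi_i\to\psi_i,\qquad\tfrac12(\psi_++\psi_-)\to\psi_1\quad\text{in }L^2,\qquad\|\psi_\pm\|^2\to2\|\psi_1\|^2 .
\]
\end{prop}

\begin{proof}
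All terms $o(1)$ refer to $R_*\to\infty$. We will choose small constants $\mu$ and $\delta$, and then a large $\ell_2$. Put $\eta=R_*^{-\ell_2}$, and replace the first wave by two copies with centres $k_\pm=k_1\pm\eta$. The other $N-1$ waves follow the rule of Lemma \ref{Ldec}. The two copies skip the multiplier steps, and are steered by one matrix $S$ at the frequency $k_1$.

\emph{Step 1: the rule for the pair.} At the radius $R=\Lambda^nR_*$, let $G_\pm$ be the data of the pair, and put
\begin{gather*}
X=\tfrac12(G_++G_-),\qquad Y=\tfrac12(G_+-G_-),\qquad d=\det(X,Y),\\
\tilde Y=\frac{\eta R}\mu Y,\qquad\tilde d=\frac{\eta R}\mu d,\qquad x_1=\frac{|X|^2}{\tilde d},\qquad x_2=\frac{|\tilde Y|^2}{\tilde d}.
\end{gather*}
We will see that $d>0$, so $x_1x_2\ge1$. For $n=0$, (c) and Cauchy's estimates give
\begin{equation}\label{ini}
\tfrac13\eta R_*|X|^2\le d\le\eta R_*^{C_1},\qquad x_2\le1,\qquad(\eta R_*)^2x_1\le3\mu ,
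\end{equation}
if $\ell_2$ is large. Here $C_1$ does not depend on $\ell_2$.

Let $Z$ be the matrix with columns $X,\tilde Y$, and set
\[
S_0=\tfrac12\log(ZZ^t/\tilde d),\qquad S=-\min\{1,t_*/\|S_0\|\}\,S_0 .
\]
By the singular value decomposition of $Z$,
\begin{equation}\label{svd}
|e^SX|^2\le e^{-2t_*}|X|^2+\tilde d,\qquad|e^S\tilde Y|^2\le e^{-2t_*}|\tilde Y|^2+\tilde d .
\end{equation}
We use this $S$ as long as $R<\eta^{\delta-1}$.

Let $T(k)$ be the frozen transfer matrix of the whole round. Put
\[
T_0=\tfrac12\big(T(k_+)+T(k_-)\big),\qquad T_1=\tfrac1{2\eta}\big(T(k_+)-T(k_-)\big).
\]
By Lemma \ref{Ldamp}, $T_0$ is a rotation times $e^S+o(1)$, and $\|T_1\|\le CR$. Also $\det T_0=1+O(\eta^2R^2)$, and $\det(T_0w,T_1w)$ lies between $cR|w|^2$ and $CR|w|^2$. Up to exponentially small errors, the values after the round are
\[
X^+=T_0X+\eta T_1Y,\qquad Y^+=T_0Y+\eta T_1X .
\]
Expanding the determinant gives
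\begin{equation}\label{dd}
1-C\mu x_2-C(\eta R)^2\le\frac{d^+}d\le1-c\mu x_2+C(\eta R)^2\Big(1+\frac{x_1}\mu\Big).
\end{equation}

We claim that, if $\mu$ is small, then in the $n$-th round
\begin{equation}\label{ind}
d\ge2^{-n}d|_{n=0},\qquad x_2\le4\Lambda,\qquad x_1\le\max\{1,\Lambda^{-3n}x_1|_{n=0}\}.
\end{equation}
The first bound keeps $d$ above a fixed negative power of $R$. So it justifies both the Lipschitz bound on $S$ and the neglect of exponentially small errors.

Assume \eqref{ind} for $n$. By \eqref{dd}, $d^+\ge d/2$, so $\tilde d^+\ge\Lambda\tilde d/2$. By \eqref{ini},
\begin{equation}\label{x1}
(\eta R)^2x_1\le(\eta R)^2+3\mu\Lambda^{-n}.
\end{equation}
Now \eqref{svd} and $e^{2t_*}\ge\Lambda^3$ give
\begin{align*}
|X^+|&\le(1+o(1))|e^SX|+C\mu|\tilde Y|\le2(\Lambda^{-3}x_1+1)^{1/2}\,\tilde d^{1/2},\\
|\tilde Y^+|&\le\Lambda\big((1+o(1))|e^S\tilde Y|+C\mu^{-1}(\eta R)^2|X|\big)\le\Lambda(2\tilde d)^{1/2}.
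\end{align*}
These imply \eqref{ind} for $n+1$.

\emph{Step 2: the pair becomes small.} The right side of \eqref{x1} has a bounded sum over the rounds. Hence \eqref{dd} gives $d\le C\,d|_{n=0}$ throughout. If $\ell_2\ge4$ and $R\ge\eta^{-3/4}$, then $x_1\le1$ by \eqref{ini} and \eqref{ind}. So $x_2\ge1$, and $d^+\le(1-c\mu/2)d$.

Choose $\delta<1/8$ so small, depending on $\mu$, that the rounds between $\eta^{-3/4}$ and $\eta^{-7/8}$ multiply $d$ by $O(\eta^{3\delta})$. Choose $\ell_2$ so large that $R_*^{C_1}\le\eta^{-\delta}$. Then $d\le C\eta^{1-\delta}$ throughout. At the first radius $R\ge\eta^{\delta-1}$, we have $d\le C\eta^{1+2\delta}$, and therefore
\[
|G_\pm|^2\le C\Big(\eta Rd+\frac d{\eta R}\Big)\le C\eta^{1+\delta}.
\]
From this radius on, take $S=0$ until $R\ge L/\eta$. By \eqref{av}, $|G_\pm|$ grows at most by a bounded factor in this period, so $R|G_\pm|^2\le C\eta^\delta$. At its end the $N+1$ centres are separated by $L/R$. We then apply Lemma \ref{Ldec} to all of them forever.

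\emph{Step 3: the limits.} By \eqref{dec}, $R_*\sum_i\|G_i(R_*)\|_{L^2}^2=o(1)$. So \eqref{inc} and \eqref{dec} show that the other waves change by $o(1)$ in $L^2$ after $R_*$. The same holds for each member of the pair once $R\ge\eta^{\delta-1}$.

Before that radius, the mean of the two frozen solutions in a round is $O(|X|+\eta R|Y|)$. By \eqref{ind} and $d\le C\,d|_{n=0}$,
\[
R\big(|X|+\eta R|Y|\big)^2\le C\Lambda^{-n}R_*|X|^2\big|_{n=0}+C(\eta R)^2\eta^{-\delta}.
\]
The square roots of the integrals of these terms have sum $o(1)$, because $\eta R\le\eta^\delta$. This proves $\frac12(\psi_++\psi_-)\to\psi_1$.

The real functions $\psi_\pm$ have different eigenvalues, so they are orthogonal. Hence $\|\psi_+-\psi_-\|=\|\psi_++\psi_-\|$. On compact sets, $\psi_+-\psi_-\to0$ in $L^2$, by Cauchy's estimates and the second part of \eqref{inc}. Thus $\psi_+-\psi_-\to0$ weakly, and $\|\psi_\pm\|^2\to2\|\psi_1\|^2$.
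\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Start with four radial waves with fixed distinct centres, and apply Lemma \ref{Ldec}. For large $r_0$ their limits are nonzero, by the second part of \eqref{inc}. Apply Proposition \ref{Pspl} repeatedly, always splitting one of the oldest waves.

At stage $N$ we have a metric $g_N$, eigenfunctions $\psi_1,\dots,\psi_N$ with distinct eigenvalues $\lambda_i$, and the vector $f_N=\sum c_i\psi_i$. Here $c_i=1$ for $N=4$, and the two descendants of a wave each receive half its coefficient. Choose disjoint open intervals $I_i\ni\lambda_i$ of total length at most $2^{-N}$. Take the next splitting radius $R_*\ge N$ so large that the following hold.
\begin{itemize}
\item[(1)] $\|f_{N+1}-f_N\|\le2^{-N}\|f_4\|$.
\item[(2)] The number $c_i\|\psi_i\|$ is multiplied by at most $3/4$ for each descendant of the split wave, and by at most $1+2^{-N}$ for every other wave.
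\item[(3)] For every metric satisfying \eqref{q} and equal to $g_N$ on $B(R_*)$, we have $\sum_ic_i\|1_{\mathbb R\setminus I_i}(H)\psi_i\|\le2^{-N}$.
\end{itemize}
Conditions (1) and (2) come from Proposition \ref{Pspl}. For (3), approximate $\psi_i$ in the graph norm of $g_N$ by $\varphi_i\in C_0^\infty$, take $B(R_*)$ to contain the supports, and use
\[
\|1_{\mathbb R\setminus I_i}(H)\psi_i\|\le\|\psi_i-\varphi_i\|+\frac{\|(H-\lambda_i)\varphi_i\|}{\operatorname{dist}(\lambda_i,\partial I_i)}.
\]

The metrics $g_N$ stabilize on compact sets to a metric satisfying \eqref{q}. Let $H$ be its Laplacian. By (1), $f_N\to f\neq0$. By (3), the spectral measure of $f$ has mass tending to $0$ outside the set $\bigcup I_i$ of stage $N$, whose length tends to $0$. So this measure is singular. Each $\lambda$ lies in at most one $I_i$, so
\[
\|1_{\{\lambda\}}(H)f\|\le\|f-f_N\|+2^{-N}+\max_ic_i\|\psi_i\| .
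\]
The right side tends to $0$ by (2), since every wave is eventually split. Thus the spectral measure of $f$ is nonzero and singular continuous.
\end{proof}

\section{Further discussions}

Theorems \ref{T2} and \ref{T3} show that, for asymptotically hyperbolic ends, the presence of singular continuous spectrum in a given interval depends on the constant in $O(1/r)$. In dimension one, by \cite{Ki}, it does not. We have not determined the optimal $\kappa_0$.

The construction in Section 7 uses the exponential growth of the end, which freezes the angular motion. It does not decide whether a potential $V=O(1/|x|)$ on $\mathbb R^n$, $n\ge2$, can have singular continuous spectrum below the energy given by Corollary \ref{C1}(ii).

\end{document}
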